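\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rmU}{\mathrm U(1)}

\title{\Large\bf THE CLASSIFICATION OF $C^*$-TENSOR CATEGORIES OF LIE TYPE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\small{\bf Abstract:}
We prove that every rigid $C^*$-tensor category with the fusion rules of a
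compact connected Lie group $G$ is the representation category of a
$q$-deformation of $G$, twisted by a $3$-cocycle on the dual of the centre.
Neither a braiding nor a fibre functor is assumed. In the unitary setting,
this extends the Kazhdan--Wenzl theorem from $\mathrm{SU}(n)$ to all Lie types.
As a first application, we solve the non-Kac case of Woronowicz's
classification problem for every simple $G$. As a second one, we reduce
principal coactions of any compact quantum group with the fusion rules of such
a $G$ to principal coactions of a twisted $q$-deformation.}

{\footnotesize\tableofcontents}

\section{Introduction and preliminaries}

A noncommutative deformation is recognized by the discrete data that it leaves
intact. For a compact Lie group, the obvious such data are the fusion rules:
the list of irreducible representations and the decompositions of their tensor
products. They tell which vector bundles can be associated with a principal
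bundle, and how these bundles multiply. The pullback methods of Hajac and
Wagner \cite{HW} yield principal coactions of any compact quantum group, while
their concrete examples rest on $\mathrm{SU}_q(2)$ and its Hopf fibration.
Behind all examples of this kind lies the question of whether the structure
group could have been quantized in some other way. For $\mathrm{SU}(n)$ it was
asked by Woronowicz \cite{Wor}. The general problem is surveyed in~\cite{NY4}.

Here we answer this question at the level of representation categories, for
all compact connected Lie groups. Our main result (Theorem~\ref{main}) says that
a rigid $C^*$-tensor category with the fusion rules of $G$ is equivalent to
$\Rep(G_q)^\omega$. The parameter $q$ consists of one number in $(0,1]$ for each
simple factor of $G$, and $\omega$ is a $3$-cocycle on the dual of the centre.
Both $q$ and the class of $\omega$ are unique.

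For $\mathrm{SU}(n)$, this is the theorem of Kazhdan and Wenzl \cite{KW} in its
unitary form \cite{Jor}. Outside type~A, the results known to us either assume a
braiding, like the theorem of Tuba and Wenzl for orthogonal and symplectic
groups \cite{TW}, or concern groups of rank at most two \cite{Mro,MPS,CE}. They
all start from generators and relations for morphisms between tensor powers of
one small object.

We proceed instead by finding the maximal torus and the root subgroups inside
the category. The key observation is that the mean of $\nu-\lambda$ over the
simple summands $V_\nu$ of $U\ot V_\lambda$, weighted by their dimensions,
decreases as $\lambda$ moves into the Weyl chamber. Being bounded, it converges,
and this forces the off-diagonal $6j$-symbols to vanish in the limit. To turn
this into restriction functors we borrow two constructions. One is the tensor
category of natural transformations used by Neshveyev and Yamashita for Poisson
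boundaries \cite{NY3}. The other is the notion of a family asymptotically
invariant under Cartan embeddings, which Vaes and Vergnioux \cite{VV} used in
rank one. For the quantum groups $G_q$ themselves, related asymptotics are
studied in~\cite{BGN}.

The main result has two applications for simple $G$. First, it determines all
non-Kac compact quantum groups with the fusion rules and dimensions of $G$. For
$\mathrm{SU}(n)$ this was done in \cite{NY2}, and we use a general theorem from
that paper. Second, without any assumption on dimensions, it identifies the
principal comodule algebras of a quantum group with the fusion rules of $G$ with
those of a twisted $q$-deformation. In the Kac case we determine the category,
but we do not list its fibre functors. Positivity is essential to our method, so
non-unitary categories are not covered. Neither are the truncated fusion rules
occurring at roots of unity.

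The rest of this section fixes notation and collects standard facts. Section~2
constructs the restriction functors to Levi subgroups, Section~3 derives the
classification from them, and Section~4 contains the applications.

By a \emph{tensor category} we always mean an essentially small $C^*$-tensor
category with simple unit, conjugates, finite direct sums and subobjects. Tensor
functors and equivalences are unitary. Our general reference is~\cite{NT}.

\subsection{Weights and Levi subgroups}

Let $G$ be a compact connected Lie group with a maximal torus $T$, character
lattice $X$, simple roots $\alpha_i$, $i\in I$, root lattice $Q$ and set of
dominant weights $X_+$. Put $h_i(\mu):=\langle\mu,\alpha_i^\vee\rangle$. We write
$\nu\le\lambda$ if $\lambda-\nu$ is a sum of simple roots. Elements of $T$ are
viewed as characters of $X$. Then the centre $Z(G)$ consists of those that are
trivial on~$Q$.

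For $S\subseteq I$, let $L_S\supseteq T$ be the Levi subgroup with simple roots
$\alpha_i$, $i\in S$, and let $Q_S$ be its root lattice. Thus $L_\emptyset=T$ and
$L_I=G$. Denote by $V^S_\lambda$ the irreducible representation of $L_S$ with
highest weight $\lambda$. We say that $\lambda\in X_+$ is \emph{$S$-large} if
$h_j(\lambda)$ is sufficiently large for all $j\notin S$, and we write
$\lambda\to_S\infty$ for the corresponding limit. We need the following classical
facts, in which $U$ is a finite-dimensional representation of $G$ and
$\lambda,\sigma\in X_+$.
\begin{enumerate}
\item[(F1)] The multiplicity of $V^I_\nu$ in $U\ot V^I_\lambda$ is at most the
multiplicity of the weight $\nu-\lambda$ in $U$. In particular,
$V^I_\nu\subseteq V^I_\lambda\ot V^I_\sigma$ implies $\nu\le\lambda+\sigma$.
\item[(F2)] The highest weights of $V^I_\lambda\ot V^I_\sigma$ that lie in
$\lambda+\sigma+Q_S$ are precisely the highest weights of
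$V^S_\lambda\ot V^S_\sigma$, counted with multiplicities.
\item[(F3)] If $\lambda$ is $S$-large, with a bound depending on $U$, then
$U\ot V^I_\lambda$ and $U|_{L_S}\ot V^S_\lambda$ have the same highest weights,
counted with multiplicities.
\end{enumerate}

\subsection{Tensor categories of Lie type}

A tensor category $\cC$ is \emph{of type $G$} if it is equipped with an
isomorphism of its fusion semiring with that of $G$. We denote its simple
objects by $V_\lambda$, $\lambda\in X_+$. The weights of an object are the weights
of the corresponding representation of $G$. Thus (F1)--(F3) apply in~$\cC$.

We write $d(U)$ for the intrinsic dimension of $U$, and $\tr$ for the normalized
categorical trace. It factors through the left partial trace
$\tr_U\ot\id\colon\End(U\ot Y)\to\End(Y)$. If $V_\eta\subseteq U\ot V_\nu$, then
$V_\nu\subseteq\bar U\ot V_\eta$, so that $d(V_\nu)\le d(U)d(V_\eta)$. Hence every
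non-zero projection in $\End(U\ot V_\nu)$ has trace at least $d(U)^{-2}$, and
\begin{equation}\label{normtr}
\|x\|\le d(U)^2\,\tr(x)\qquad\text{for all positive }x\in\End(U\ot V_\nu).
\end{equation}

The category $\cC$ is graded by $X/Q$. Multiplying its associator by a
normalized cocycle $\omega\in Z^3(X/Q;\rmU)$ gives a tensor category $\cC^\omega$
of type $G$ with the same dimensions.

A tensor category of type $T$ is a twist of the category $\Hilb_X$ of
finite-dimensional $X$-graded Hilbert spaces. It is determined by its class in
$H^3(X;\rmU)=\Hom(\Lambda^3X,\rmU)$, that is, by the alternation $A$ of its
associator. In a strict category, $A$ can be read off as follows. Take simple
objects $a,b,c$ and any unitaries $s_{ab}\colon a\ot b\to b\ot a$, $s_{ac}$,
$s_{bc}$. Then
\begin{equation}\label{YB}
(1\ot s_{ab})(s_{ac}\ot1)(1\ot s_{bc})
=A(a,b,c)\,(s_{bc}\ot1)(1\ot s_{ac})(s_{ab}\ot1).
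\end{equation}
Indeed, in a skeletal model the two sides together involve six associators, one
for each permutation of $a,b,c$.

\subsection{Twisted $q$-deformations}\label{twisted}

Let $q=(q_i)_{i\in I}$ be positive numbers satisfying
\begin{equation}\label{qq}
q_i^{\,h_i(\alpha_j)}=q_j^{\,h_j(\alpha_i)}.
\end{equation}
This leaves one free parameter for each simple factor of $G$. Put
$[n]_s:=(s^n-s^{-n})/(s-s^{-1})$ and $[n]_1:=n$. An object of $\Rep(G_q)$ is a
finite-dimensional $X$-graded Hilbert space with operators $E_i$ of degree
$\alpha_i$ such that
\begin{equation}\label{DJ}
[E_i,\,q_j^{-h_j}E_j^*]=\delta_{ij}\,[h_i]_{q_i}.
\end{equation}
Here and below, functions on $X$ act diagonally. The Serre relations hold
automatically, because such a space is a direct sum of simple highest weight
modules, and these are determined by their highest weights. The simple objects
have the classical characters. The tensor product is given by
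$\Delta(E_i)=E_i\ot q_i^{h_i}+1\ot E_i$. Inverting the parameter of a simple
factor does not change $\Rep(G_q)$, up to an equivalence preserving highest
weights. To see this, exchange $E_i$ with a multiple of $E_i^*$ in that factor
and apply the opposition involution of its Dynkin diagram.

For $\tau=(\tau_i)\in Z(G)^I$, the formula
\begin{equation}\label{cotau}
\Delta(E_i)=E_i\ot\tau_iq_i^{h_i}+1\ot E_i
\end{equation}
defines another tensor product on the same objects. The result is the
representation category of a compact quantum group $G_q^\tau$, introduced in
\cite{NY1}. Let $\tau\colon Q\times X/Q\to\rmU$ also denote the bicharacter with
$\tau(\alpha_i,\cdot)=\tau_i$. Choose a section $s$ of $X\to X/Q$ with $s(0)=0$,
and put $J(\mu,\nu):=\tau(\mu-s(\mu),\nu)$. Conjugation by $J$ turns the untwisted
coproduct into \eqref{cotau}. Moreover,
$\partial J(\mu,\nu,\eta)=\tau(s(\mu+\nu)-s(\mu)-s(\nu),\eta)$ depends only on
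classes modulo $Q$. Therefore
\begin{equation}\label{tauomega}
\Rep(G_q^\tau)\simeq\Rep(G_q)^{\omega_\tau}
\qquad\text{for some }\omega_\tau\in Z^3(X/Q;\rmU).
\end{equation}
Conjugating \eqref{cotau} by a cocycle $\theta\in Z^2(X;\rmU)$ yields a further
compact quantum group $G_q^{\tau,\theta}$ with the same representation category.

\section{Restriction to Levi subgroups}

Throughout this section, $\cC$ is a strict tensor category of type $G$ and $S$
is a proper subset of $I$. We fix $\kappa\in X_+$ with $h_i(\kappa)=0$ for
$i\in S$ and $h_j(\kappa)>0$ for $j\notin S$.

Call an isometry $w\colon V_\nu\to V_\lambda\ot V_\sigma$ \emph{$S$-leading} if
$\lambda+\sigma-\nu\in Q_S$. In this case $h_j(\nu)\ge h_j(\lambda)$ for
$j\notin S$. The \emph{Cartan isometry}
$V_{\lambda+\sigma}\to V_\lambda\ot V_\sigma$, which is unique up to a phase, is
always $S$-leading. By (F2), it is the only one if $S=\emptyset$, or if one of
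$\lambda,\sigma$ is a multiple of~$\kappa$.

For $U\in\cC$ and $a\in X/Q_S$, let $P_a^\lambda\in\End(U\ot V_\lambda)$ be the
projection onto the sum of all simple subobjects $V_{\lambda+\mu}$ with
$\mu\in a$. By (F1), it vanishes unless $a$ contains a weight of~$U$.

\subsection{Monotonicity of the mean weight}

The following lemma is the analytic core of the paper.

\begin{lem}\label{drift}
For all $U\in\cC$ and $a\in X/Q_S$,
\begin{equation}
\big\|(P_a^\lambda\ot1)(1_U\ot w)-(1_U\ot w)P_a^\nu\big\|\longrightarrow0
\qquad\text{as }\lambda\to_S\infty,
\end{equation}
uniformly in $\sigma$, $\nu$ and $S$-leading isometries
$w\colon V_\nu\to V_\lambda\ot V_\sigma$.
\end{lem}

\begin{proof}
Choose a homomorphism $\ell\colon X/Q_S\to\R$ with $\ell(\alpha_j)=1$ for
$j\notin S$, and define the \emph{mean weight}
\begin{equation}
m(\lambda):=\sum_a\ell(a)\,\tr(P^\lambda_a).
\end{equation}
This is a bounded function on $X_+$, since $U$ has finitely many weights.

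Given an $S$-leading isometry $w$, consider the unital completely positive map
\begin{equation}
\psi\colon\End(U\ot V_\lambda)\longrightarrow\End(U\ot V_\nu),\qquad
\psi(x):=(1\ot w)^*(x\ot1)(1\ot w).
\end{equation}
As $V_\lambda$ is simple, $(\tr_U\ot\id)(x)=\tr(x)1$. Hence
$(\tr_U\ot\id)(\psi(x))=\tr(x)w^*w$, so that $\psi$ preserves the trace.
Consequently, the numbers
\begin{equation}
\pi(a,b):=\tr\big(P_b^\nu\,\psi(P_a^\lambda)\,P_b^\nu\big)\ge0
\end{equation}
satisfy $\sum_b\pi(a,b)=\tr(P_a^\lambda)$ and $\sum_a\pi(a,b)=\tr(P_b^\nu)$.

Suppose that $\pi(a,b)\ne0$. Then $V_{\nu+\mu'}$ embeds in
$V_{\lambda+\mu}\ot V_\sigma$ for some $\mu\in a$ and $\mu'\in b$. By (F1),
$\nu+\mu'\le\lambda+\mu+\sigma$. Since $\lambda+\sigma-\nu\in Q_S$, the class $a-b$
is a sum of classes of roots $\alpha_j$ with $j\notin S$. Thus either $a=b$ or
$\ell(a)-\ell(b)\ge1$. We conclude that
\begin{equation}\label{mono}
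m(\lambda)-m(\nu)=\sum_{a,b}\big(\ell(a)-\ell(b)\big)\pi(a,b)
\ \ge\ \sum_{a\ne b}\pi(a,b)\ \ge\ 0 .
\end{equation}

Next, we claim that $m(\lambda)\to\inf m$ as $\lambda\to_S\infty$. Fix
$\lambda_0\in X_+$. For $\lambda\in X_+$, choose a summand $V^S_{\sigma_0}$ of
$\overline{V^S_{\lambda_0}}\ot V^S_\lambda$. Then $\lambda-\sigma_0$ is a weight of
$V^S_{\lambda_0}$, so that $\sigma_0\in X_+$ once $\lambda$ is $S$-large. By
Frobenius reciprocity and (F2), there is an $S$-leading isometry
$V_\lambda\to V_{\lambda_0}\ot V_{\sigma_0}$. Now \eqref{mono} gives
$m(\lambda)\le m(\lambda_0)$, which proves the claim.

Finally, for $a\ne b$, the estimates \eqref{normtr} and \eqref{mono} yield
\begin{equation}
\big\|(P_a^\lambda\ot1)(1\ot w)P_b^\nu\big\|^2\le d(U)^2\,\pi(a,b)
\le d(U)^2\big(m(\lambda)-\inf m\big).
\end{equation}
The right-hand side does not depend on $w$ and tends to zero. The difference in
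the statement is a signed sum of boundedly many such off-diagonal terms.
\end{proof}

\subsection{Stable families form a tensor category of type $L_S$}

Let $U,U'\in\cC$. A bounded family
$f=(f_\lambda)_{\lambda\in X_+}$ of morphisms
$f_\lambda\colon U\ot V_\lambda\to U'\ot V_\lambda$ extends uniquely to a natural
transformation $f_Y\colon U\ot Y\to U'\ot Y$, $Y\in\cC$. As in \cite{NY3}, such
families are the morphisms of a strict monoidal $*$-category with the same objects
as $\cC$, where
\begin{equation}
(1_Y\ot f)_\lambda:=1_Y\ot f_\lambda,\qquad
(f\ot1_Y)_\lambda:=f_{Y\ot V_\lambda}.
\end{equation}
Call $f$ \emph{null} if $\|f_\lambda\|\to0$ as $\lambda\to_S\infty$. Call it
\emph{stable} if
\begin{equation}\label{stable}
\big\|(f_\lambda\ot1)(1_U\ot w)-(1_{U'}\ot w)f_\nu\big\|\longrightarrow0
\qquad\text{as }\lambda\to_S\infty,
\end{equation}
uniformly in $S$-leading isometries $w\colon V_\nu\to V_\lambda\ot V_\sigma$, and
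if the same holds for $f^*$.

Null families are stable, and by (F1) they form a tensor ideal. Stable families
are clearly closed under linear combinations, adjoints, composition and
$f\mapsto1_Y\ot f$. They are also closed under $f\mapsto f\ot1_Y$. To see this,
decompose $Y\ot V_\nu$ and $Y\ot V_\lambda$ into simple summands. By (F1), their
number is bounded independently of $\nu$ and $\lambda$. The matrix entries of
$1_Y\ot w$ are contractive multiples of isometries
$V_{\nu+\mu'}\to V_{\lambda+\mu}\ot V_\sigma$, where $\mu$ and $\mu'$ are weights of
$Y$. If $\mu-\mu'\in Q_S$, the isometry is $S$-leading, and \eqref{stable} applies
to it. All other entries tend to zero uniformly by Lemma~\ref{drift}. Adding up
the entries gives \eqref{stable} for $f\ot1_Y$.

Let $\cD_S(U,U')$ be the space of stable families modulo null ones, with the norm
$\|f\|:=\limsup_{\lambda\to_S\infty}\|f_\lambda\|$. For fixed $n$ and $S$-large
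$\nu$, there is a Cartan isometry $V_\nu\to V_{n\kappa}\ot V_{\nu-n\kappa}$.
Applying \eqref{stable} to it gives $\|f\|\le\liminf_n\|f_{n\kappa}\|$, whence
\begin{equation}\label{ev}
\|f\|=\lim_{n\to\infty}\|f_{n\kappa}\|.
\end{equation}
Thus $\cD_S(U,U')$ embeds in an ultraproduct of the spaces
$\Hom(U\ot V_{n\kappa},U'\ot V_{n\kappa})$, whose dimensions are bounded. In
particular, it is finite dimensional, and the unit object is simple.

We denote by $\cD_S$ the completion of this category with respect to subobjects.
Every morphism $g$ of $\cC$ defines a stable family $(g\ot1)_\lambda$, so that there
is a tensor functor $\cC\to\cD_S$. All objects of $\cD_S$ are subobjects of objects
of $\cC$, and therefore have conjugates. Hence $\cD_S$ is a tensor category. A
family that is stable or null for $S$ has the same property for $\emptyset$. This
gives tensor functors
\begin{equation}\label{chain}
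\cC\longrightarrow\cD_S\longrightarrow\cD_\emptyset,
\end{equation}
whose composition does not depend on $S$. We also put $\cD_I:=\cC$.

By Lemma~\ref{drift}, the families $P_a:=(P_a^\lambda)_\lambda$ are stable. They
commute with all morphisms, and on a tensor product we have
$P_a=\sum_{b+c=a}P_b\ot P_c$. Thus they grade $\cD_S$ by $X/Q_S$. Let $t_{V_\nu}$
be the projection $P_{\nu+Q_S}$ on $V_\nu$, and let $M_\nu\in\cD_S$ be its range.
Its component at $\sigma$ is the projection onto the $S$-leading summands of
$V_\nu\ot V_\sigma$. For any $Y\in\cC$, let $t_Y$ be the projection acting as
$t_{V_\nu}$ on each simple summand $V_\nu$ of $Y$ in~$\cC$.

\begin{lem}\label{lead}
Let $U\in\cC$ and $\lambda=n\kappa$. For large $n$, the projections
$1_U\ot t_{V_\lambda}$ and $t_{U\ot V_\lambda}$ are at distance less than one. In
particular,
\begin{equation}\label{UM}
U\ot M_\lambda\cong\bigoplus_{V_\nu\subseteq U\ot V_\lambda}M_\nu ,
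\end{equation}
where the summands are counted with multiplicities.
\end{lem}

\begin{proof}
Let $e,e'\in\End(U\ot V_\lambda\ot V_\sigma)$ be the components of these two
projections at $\sigma\in X_+$. Then $e=1\ot ww^*$, where
$w\colon V_{\lambda+\sigma}\to V_\lambda\ot V_\sigma$ is the Cartan isometry. By the
definition of $e'$,
\begin{equation}
e'(1\ot w)=\sum_a(P^\lambda_a\ot1)(1\ot w)P_a^{\lambda+\sigma}.
\end{equation}
Hence Lemma~\ref{drift} shows that $\|(1-e')e\|\to0$ as $n\to\infty$, uniformly
in~$\sigma$.

Now take $n$ large. By (F3), the range of $e$ has the highest weights of
$U\ot V^S_{\lambda+\sigma}$. By (F3) and (F2), the range of $e'$ has the highest
weights of $(U\ot V^S_\lambda)\ot V^S_\sigma$. These two representations of $L_S$
are isomorphic because $V^S_\lambda$ is one dimensional. So $e$ and $e'$ are
equivalent projections in a finite-dimensional $C^*$-algebra. For such
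projections, $\|e-e'\|=\|(1-e')e\|$.
\end{proof}

\begin{thm}\label{levi}
The tensor category $\cD_S$ is of type $L_S$. On fusion semirings, the functors
\eqref{chain} induce the restriction from $G$ to $L_S$ and from $L_S$ to~$T$.
\end{thm}

\begin{proof}
The component of $t_{V_\nu}$ at $n\kappa$ has the simple range $V_{\nu+n\kappa}$. By
\eqref{ev}, the objects $M_\nu$, $\nu\in X_+$, are therefore simple and pairwise
non-isomorphic. The product $M_\nu\ot M_\eta$ is the part of $V_\nu\ot V_\eta$ of
degree $\nu+\eta+Q_S$. Hence $M_\nu\ot M_\eta\cong M_{\nu+\eta}$ whenever the Cartan
summand is the only $S$-leading one.

Let us check that $M_\kappa$ is invertible. Its conjugate is contained in the part
$N$ of $\bar V_\kappa$ of degree $-\kappa+Q_S$. The only weight of $\bar V_\kappa$ in
this class is $-\kappa$, and it has multiplicity one. So the component at $n\kappa$
of the projection defining $N\ot M_\kappa$ has the simple range $V_{n\kappa}$. By
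\eqref{ev}, $N\ot M_\kappa$ is simple. Thus $\bar M_\kappa\ot M_\kappa$ is the unit
object.

Now \eqref{UM} shows that every simple object of $\cD_S$ has the form
$M_{\nu-n\kappa}:=M_\nu\ot M_\kappa^{-n}$ with $\nu\in X_+$. By the first paragraph,
this labels the simple objects bijectively by the dominant weights of~$L_S$.

For $S=\emptyset$, we obtain $M_\mu\ot M_{\mu'}\cong M_{\mu+\mu'}$ for all
$\mu,\mu'\in X$, so that $\cD_\emptyset$ is of type $T$. By \eqref{UM} and (F3), every
$U\in\cC$ decomposes in $\cD_\emptyset$ according to its weights.

For general $S$ and $\nu\in X_+$, the image of $M_\nu$ in $\cD_\emptyset$ is the part
of $V_\nu$ with weights in $\nu+Q_S$. It has the character of $V^S_\nu$. Tensoring
with $M_\kappa^{-n}$ extends this to all simple objects of $\cD_S$. As the
irreducible characters of $L_S$ are linearly independent, $\cD_S$ has the fusion
rules of~$L_S$.
\end{proof}

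\section{The reconstruction of quantum groups from fusion rules}

We keep the category $\cC$ and assume that $I\ne\emptyset$. Our plan is to extract
one operator $E_i$ from each of the categories $\cD_i:=\cD_{\{i\}}$, and then to
show that these operators satisfy~\eqref{DJ}.

\subsection{Semisimple rank one}

Fix $i\in I$, and write $\alpha:=\alpha_i$, $h:=h_i$ and $X_0:=\ker h$. By
Theorem~\ref{levi}, each $\gamma\in X_0$ labels an invertible object $g_\gamma$ of
$\cD_i$. There are two cases.
\begin{enumerate}
\item[(a)] $h(X)=\Z$. Choose $\varpi$ with $h(\varpi)=1$. Then
$X=X_0\oplus\Z\varpi$. Let $V\in\cD_i$ be the simple object with weights $\varpi$ and
$\varpi-\alpha$.
\item[(b)] $h(X)=2\Z$. Then $X=X_0\oplus\Z\alpha$. Let $V\in\cD_i$ be the simple
object with weights $\alpha$, $0$ and $-\alpha$.
\end{enumerate}
In both cases, every simple object of $\cD_i$ is a summand of some
$V^{\ot n}\ot g_\gamma$. Also, there are unitaries
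$u_\gamma\colon g_\gamma\ot V\to V\ot g_\gamma$ in $\cD_i$, unique up to a phase.

In case (a), put $z:=2\varpi-\alpha\in X_0$, and let $r\colon g_z\to V\ot V$ be a
non-zero morphism. In $\cD_\emptyset$ it has two components, with values in
$M_\varpi\ot M_{\varpi-\alpha}$ and $M_{\varpi-\alpha}\ot M_\varpi$. Both are non-zero,
because $r$ corresponds to an isomorphism $\bar V\ot g_z\to V$.

\begin{lem}\label{assoc}
The alternating form $A$ of $\cD_\emptyset$ factors through $X/Q$.
\end{lem}

\begin{proof}
We must show that $A(\cdot,\cdot,\alpha)=1$. Take $\beta,\gamma\in X_0$, and form both
composites in \eqref{YB} for the triple $g_\beta,g_\gamma,V$, using $u_\beta$ and
$u_\gamma$. They are unitaries between the same simple objects of $\cD_i$, so they
differ by a single scalar. Decomposing $V$ in $\cD_\emptyset$, we see that
$A(\beta,\gamma,\mu)$ is the same for all weights $\mu$ of $V$. Hence
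$A(\beta,\gamma,\alpha)=1$. This settles case~(b).

In case (a), the unitary $(1\ot u_\gamma)(u_\gamma\ot1)$ intertwines $1\ot rr^*$ with
$rr^*\ot1$, because these are equal multiples of isotypic projections. An
off-diagonal entry of $rr^*$ is a non-zero multiple of a unitary
$M_\varpi\ot M_{\varpi-\alpha}\to M_{\varpi-\alpha}\ot M_\varpi$. Comparing with
\eqref{YB}, we get $A(\gamma,\varpi,\varpi-\alpha)=1$. Thus
$A(\gamma,\varpi,\alpha)=1$ as well.
\end{proof}

For any abelian group $\Gamma$, the natural map $\Lambda^3\Gamma\to H_3(\Gamma;\Z)$ is
injective \cite[Theorem~V.6.4]{Bro}. Since $\rmU$ is divisible, $A$ is the
alternation of a cocycle $\omega_0\in Z^3(X/Q;\rmU)$. All categories and functors in
\eqref{chain} are graded by $X/Q$, so that we can twist them simultaneously by
$\omega_0^{-1}$. This does not affect the conclusions of Lemma~\ref{lead} and
Theorem~\ref{levi}. Having done so, we fix a tensor equivalence
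\begin{equation}\label{fibre}
\cD_\emptyset\simeq\Hilb_X .
\end{equation}
Objects of $\cC$ and $\cD_i$ now become graded Hilbert spaces, and morphisms become
linear maps of degree zero. A \emph{natural operator} $E$ on one of these categories
is a family of linear operators on its objects that commutes with all its
morphisms. We write $\Delta(E)$ for its action on tensor products.

We record a computation that is used twice. Let $E$ and $E'$ be natural operators
of degrees $\alpha$ and $\alpha'$. Assume that $\Delta(E)=E\ot\chi+1\ot E$ and
$\Delta(E')=E'\ot\chi'+1\ot E'$ for some $\chi,\chi'\in\Hom(X,\C^\times)$. Put
$\zeta:=1/\overline{\chi'}$ and $F:=\zeta E'^*$. Then $\Delta(F)=F\ot1+\zeta\ot F$, and
\begin{equation}\label{comm}
\Delta([E,F])=[E,F]\ot\chi+\zeta\ot[E,F]
+\Big(\frac{\overline{\chi'(\alpha)}}{\chi(\alpha')}-1\Big)\,\zeta E\ot F\chi .
\end{equation}

\begin{lem}\label{rankone}
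There exist $q_i>0$, an element $k_i\in T$ with $k_i(\alpha_i)=1$, and a natural
operator $E_i$ of degree $\alpha_i$ on $\cD_i$ such that
\begin{equation}\label{sl2}
\Delta(E_i)=E_i\ot k_iq_i^{h_i}+1\ot E_i,\qquad
[E_i,\,q_i^{-h_i}E_i^*]=[h_i]_{q_i}.
\end{equation}
\end{lem}

\begin{proof}
We drop the index $i$, and we identify each $g_\gamma$ with $\C$ placed in degree
$\gamma$. Then $u_\gamma$ is a diagonal matrix with entries $u_\gamma(\mu)$ indexed by
the weights of $V$. Put
\begin{equation}\label{chi}
\chi(\gamma):=u_\gamma(\mu+\alpha)/u_\gamma(\mu),\qquad\gamma\in X_0,
\end{equation}
where $\mu$ and $\mu+\alpha$ are weights of $V$. In case (b), this does not depend on
$\mu$. Indeed, $u_\gamma\ot u_\gamma$ preserves the line spanned by the
non-degenerate invariant vector of $V\ot V$, whence
$u_\gamma(\alpha)u_\gamma(-\alpha)=u_\gamma(0)^2$. As $u_{\beta+\gamma}$ is proportional
to $u_\beta u_\gamma$, formula \eqref{chi} defines a unitary character of~$X_0$.

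We shall extend $\chi$ to $X$ and define $E$ on $V$. We put $E=0$ on each $g_\gamma$,
and use $\Delta(E)=E\ot\chi+1\ot E$ to define $E$ on all tensor words in $V$ and the
$g_\gamma$. By \eqref{chi}, it then commutes with every $u_\gamma$. Hence it suffices
to check naturality on the words $V^{\ot n}\ot g_\gamma$.

In case (a), choose an orthonormal basis $v_+,v_-$ of $V$ of weights $\varpi$ and
$\varpi-\alpha$. We can assume that $r=v_+\ot v_--p\,v_-\ot v_+$ with $p\ne0$. The
morphism $(1\ot r^*)(r\ot1)$ is proportional to $u_z$. It multiplies $v_+$ by
$-\bar p$ and $v_-$ by $-p$, so that $\chi(z)=\bar p/p$. Define
\begin{equation}
\chi(\varpi):=p^{-1},\qquad q:=|p|^{-1},\qquad Ev_-:=q^{-1/2}v_+,\qquad Ev_+:=0 .
\end{equation}
Then $\chi(\varpi-\alpha)=\chi(z-\varpi)=\bar p$ and $\chi(\alpha)=q^2$. The value of
$\chi(\varpi)$ gives $\Delta(E)r=0$, and the value of $\chi(\varpi-\alpha)$ gives
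$r^*\Delta(E)=0$. Thus $E$ commutes with $r$ and~$r^*$.

Let $n\le n'$. A non-zero morphism between $V^{\ot n}\ot g_\gamma$ and
$V^{\ot n'}\ot g_\beta$ exists only if $n'=n+2l$ and $\gamma=\beta+lz$. In this case
$r^{\ot l}$ embeds the former object in the latter. So it remains to consider
$\End(V^{\ot n'})$. By the fusion rules, its dimension is the $n'$-th Catalan number.
It contains the copies of $rr^*$ acting on adjacent factors. After conjugation by a
diagonal unitary that replaces $p$ by $|p|$, these are the standard Temperley--Lieb
generators for $\mathrm{SU}_{|p|}(2)$. They generate an algebra of the same
dimension, hence all of $\End(V^{\ot n'})$. Therefore $E$ is natural.

In case (b), $V$ generates a tensor category of type $\mathrm{SO}(3)$. By
Tannaka--Krein duality \cite{Wor}, it comes from a compact quantum group containing a
circle that acts on $V$ with weights $1,0,-1$. Mrozinski \cite{Mro} proved that a
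compact quantum group with the fusion rules of $\mathrm{SO}(3)$ is the quantum
automorphism group of a finite-dimensional $C^*$-algebra with a faithful state. As a
representation, this algebra is $\C\oplus V$. Here it has dimension four and carries
a non-trivial circle action, so that it is $\mathrm{Mat}_2(\C)$. The quantum group is
then $\mathrm{SO}_q(3)$ for some $q>0$ \cite{Sol}, and the circle is its maximal
torus. This provides $E$ on tensor powers of $V$, with $\chi(\alpha):=q^2$. Non-zero
morphisms between $V^{\ot n}\ot g_\gamma$ and $V^{\ot n'}\ot g_\beta$ exist only for
$\beta=\gamma$, and they come from $\Hom(V^{\ot n},V^{\ot n'})$. So $E$ is again
natural.

In both cases, $E$ extends to subobjects and direct sums, and $\chi=kq^h$ with
$k\in T$ and $k(\alpha)=1$. Put $F:=kq^{-h}E^*$. By \eqref{comm}, both $[E,F]$ and
$k[h]_q$ satisfy the equation $\Delta(x)=x\ot kq^h+kq^{-h}\ot x$. They agree on $V$ and
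on all $g_\gamma$, hence everywhere. Since $k$ commutes with $E$, this
proves~\eqref{sl2}.
\end{proof}

\subsection{Tensor categories of Lie type are twisted $q$-deformations}

By \eqref{chain}, all the $E_i$ are natural operators on $\cC$. The next lemma supplies
the relations between different indices.

\begin{lem}\label{mixed}
Let $E_i$, $i\in I$, be non-zero natural operators on $\cC$ of degrees $\alpha_i$.
Assume that $\Delta(E_i)=E_i\ot\chi_i+1\ot E_i$ with $\chi_i\in\Hom(X,\C^\times)$, and
put $F_j:=\overline{\chi_j}^{\,-1}E_j^*$. Then, for $i\ne j$,
\begin{equation}
[E_i,F_j]=0\qquad\text{and}\qquad\chi_i(\alpha_j)=\overline{\chi_j(\alpha_i)} .
\end{equation}
\end{lem}

\begin{proof}
Put $R:=[E_i,F_j]$. Let $\xi_\nu\in V_\nu$ be a unit vector of weight $\nu$. None of
$\nu\pm(\alpha_i-\alpha_j)$ and $\nu+\alpha_j$ is a weight of $V_\nu$. Hence
\begin{equation}\label{kill}
R\,\xi_\nu=0,\qquad \xi_\nu^*R=0,\qquad\xi_\nu^*F_j=0 .
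\end{equation}
Take $U\in\cC$ and $\xi\in U$, and apply Lemma~\ref{lead} with $S=\emptyset$. The
projection $1\ot t_{V_\lambda}$ has the range $U\ot\xi_\lambda$. The range of
$t_{U\ot V_\lambda}$ is spanned by the vectors $\xi_\nu$ of the simple subobjects of
$U\ot V_\lambda$. Since the two projections are at distance less than one, the first
maps the range of the second onto its own range. Thus $\xi=(1\ot\xi_\lambda^*)\eta$
for some $\eta$ in the range of $t_{U\ot V_\lambda}$.

By naturality and \eqref{kill}, $\Delta(R)\eta=0$. Again by \eqref{kill}, the map
$1\ot\xi_\lambda^*$ annihilates the last two terms of \eqref{comm}. Therefore
\begin{equation}
0=(1\ot\xi_\lambda^*)\Delta(R)\eta=\chi_i(\lambda)\,R\,\xi .
\end{equation}
So $R=0$. Now only the last term of \eqref{comm} is left, and its coefficient must
vanish because $E_i\ne0$ and $F_j\ne0$.
\end{proof}

We are ready for our main result.

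\begin{thm}\label{main}
Let $G$ be a compact connected Lie group, and let $\cC$ be a rigid $C^*$-tensor
category with the fusion rules of $G$. Then there exist $q\in(0,1]^I$ satisfying
\eqref{qq}, a cocycle $\omega\in Z^3(X/Q;\rmU)$, and a unitary tensor equivalence
\begin{equation}
\cC\simeq\Rep(G_q)^\omega
\end{equation}
preserving highest weights. The parameter $q$ and the cohomology class of $\omega$ are
uniquely determined by these conditions.
\end{thm}

\begin{proof}
For a torus there is nothing to prove, so let $I\ne\emptyset$. As above, we twist $\cC$
by $\omega_0^{-1}$ and fix the equivalence \eqref{fibre}. Apply Lemma~\ref{mixed} to the
operators of Lemma~\ref{rankone}, with $\chi_i=k_iq_i^{h_i}$. The absolute values in
$\chi_i(\alpha_j)=\overline{\chi_j(\alpha_i)}$ give \eqref{qq}, and the phases give
$k_i(\alpha_j)k_j(\alpha_i)=1$. Recall also that $k_i(\alpha_i)=1$. Since the simple roots
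are linearly independent, there is a real skew-symmetric bilinear form $B$ on $X$ with
$k_i(\alpha_j)=\mathrm e^{2\mathrm iB(\alpha_i,\alpha_j)}$. Put
\begin{equation}
b_i:=\mathrm e^{\mathrm iB(\alpha_i,\cdot)}\in T,\qquad\tau_i:=k_ib_i^{-2}\in Z(G).
\end{equation}

Let us change the tensor structure of the equivalence \eqref{fibre} by the $2$-cocycle
$\Omega:=\mathrm e^{\mathrm iB}$. This replaces $\Delta$ by $\Omega^{-1}\Delta(\cdot)\Omega$,
which sends $E_i$ to $E_i\ot\chi_ib_i^{-1}+b_i\ot E_i$. Hence the operators
$E_i':=E_ib_i^{-1}$ obey \eqref{cotau} for the new tensor structure. They still satisfy the
second equation of \eqref{sl2}, because $b_i(\alpha_i)=1$. Lemma~\ref{mixed} holds for any
choice of \eqref{fibre}, so that it applies to the $E_i'$. As $\tau_j$ commutes with all of
them, it yields the remaining relations~\eqref{DJ}.

Thus we have constructed a tensor functor $\cC^{\omega_0^{-1}}\to\Rep(G_q^\tau)$. It sends
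$V_\lambda$ to a module with the character of $V_\lambda^I$, that is, to the simple module of
highest weight $\lambda$. So it is an equivalence:
\begin{equation}\label{result}
\cC^{\omega_0^{-1}}\simeq\Rep(G_q^\tau).
\end{equation}
By \eqref{tauomega}, $\cC\simeq\Rep(G_q)^{\omega_\tau\omega_0}$. Inverting the parameters of
some simple factors, we arrange that $q\in(0,1]^I$. This proves existence.

The dimension of the adjoint representation of a simple factor is strictly decreasing in
the parameter of this factor on $(0,1]$. Hence $q$ is unique. To treat $\omega$, we adapt the
analysis of invariant cocycles from \cite{NT2}. An equivalence
$\Rep(G_q)^\omega\simeq\Rep(G_q)^{\omega'}$ preserving highest weights gives natural unitary
endomorphisms $\cJ_{U,U'}$ of $U\ot U'$ such that
\begin{equation}\label{cocy}
\cJ_{U\ot U',U''}(\cJ_{U,U'}\ot1)=\epsilon\,\cJ_{U,U'\ot U''}(1\ot\cJ_{U',U''}),
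\qquad\epsilon=(\omega/\omega')^{\pm1}.
\end{equation}
Let $\cJ$ act on $V_{\lambda+\mu}\subseteq V_\lambda\ot V_\mu$ by the scalar $c(\lambda,\mu)$. By
\eqref{cocy}, $\epsilon^{-1}$ is the coboundary of $c$ on $X_+$. For regular $\lambda$ and $\mu$,
let $\cJ$ act on $V_{\lambda+\mu-\alpha_i}$ by $c(\lambda,\mu)r_i(\lambda,\mu)$.

For regular $\lambda,\mu,\eta$, the space of highest weight vectors of weight
$\lambda+\mu+\eta-\alpha_i$ in $V_\lambda\ot V_\mu\ot V_\eta$ is two dimensional. Each side of
\eqref{cocy} is diagonal in the orthogonal basis given by its bracketing. One basis contains a
vector that is lowered in exactly the first two tensor factors. The other contains a vector
lowered in exactly the last two. These vectors are neither parallel nor orthogonal, so that
both sides are scalar. Equating the four eigenvalues gives
\begin{equation}
r_i(\lambda,\mu)\frac{c(\lambda+\mu-\alpha_i,\eta)}{c(\lambda+\mu,\eta)}
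=r_i(\lambda+\mu,\eta)=r_i(\lambda,\mu+\eta)
=r_i(\mu,\eta)\frac{c(\lambda,\mu+\eta-\alpha_i)}{c(\lambda,\mu+\eta)} .
\end{equation}
Fix a regular $\kappa\in X_+$ and put $r_i(\nu):=r_i(\kappa,\nu-\kappa)$. For $\emptyset$-large
$\lambda$ and $\mu$, we obtain $r_i(\lambda,\mu)=r_i(\lambda+\mu)$ and
\begin{equation}\label{shift}
\frac{c(\lambda-\alpha_i,\mu)}{c(\lambda,\mu)}=\frac{r_i(\lambda+\mu)}{r_i(\lambda)},\qquad
\frac{c(\lambda,\mu-\alpha_i)}{c(\lambda,\mu)}=\frac{r_i(\lambda+\mu)}{r_i(\mu)} .
\end{equation}
Computing $c(\lambda-\alpha_i,\mu-\alpha_j)$ in two ways shows that
$r_i(\nu)r_j(\nu-\alpha_i)=r_j(\nu)r_i(\nu-\alpha_j)$. Hence the $r_i$ form a closed
$1$-cochain on the cubical lattice with edges $\alpha_i$, far from the walls. The chamber is
convex, so that, after moving further from the walls, we can write
$r_i(\nu)=y(\nu)/y(\nu-\alpha_i)$ for a $\rmU$-valued function $y$. By \eqref{shift}, for large
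weights the cochain $c(\lambda,\mu)y(\lambda+\mu)y(\lambda)^{-1}y(\mu)^{-1}$ depends only on
classes modulo $Q$. It has the same coboundary as $c$. Therefore $\epsilon$ is a coboundary
on~$X/Q$.
\end{proof}

\begin{cor}
If $G$ has trivial centre, in particular if $G$ is $\mathrm G_2$, $\mathrm F_4$ or $\mathrm E_8$,
then the categories $\Rep(G_q)$ are the only tensor categories of type $G$. Such a category is
equivalent to $\Rep(G)$ as soon as its objects have the classical dimensions.
\end{cor}

\section{Applications to compact quantum groups and their principal coactions}

From now on, the Lie algebra of $G$ is simple. Then $X/Q$ is generated by at most two elements,
so that $\Lambda^3(X/Q)=0$ and we can take $\omega_0=1$ in \eqref{result}. Also, by \eqref{qq}, the
numbers $q_i$ are all less than one, all equal to one, or all greater than one.

\subsection{Woronowicz's problem}

\begin{thm}\label{wor}
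Let $H$ be a compact quantum group with the fusion rules of $G$.
\begin{enumerate}
\item[(i)] There is a tensor equivalence $\Rep(H)\simeq\Rep(G_q^\tau)$ for some $q$ and $\tau$.
\item[(ii)] Assume in addition that the irreducible representations of $H$ have the same
dimensions as those of $G$. If $H$ is of Kac type, then $q=1$. Otherwise $q\neq1$ and
$H\cong G_q^{\tau,\theta}$ for some $\theta\in Z^2(X;\rmU)$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is \eqref{result}. A compact quantum group is of Kac type if and only if its intrinsic
dimensions equal the dimensions of the underlying spaces. Under the assumption of (ii), this
means that $q=1$.

Let $q\ne1$. The forgetful functor of $H$ is a dimension-preserving fibre functor on
$\Rep(G_q^\tau)$. The quantum group $G_q^\tau$ is coamenable, as it has the fusion rules and
dimensions of $G$ \cite{Ban}. By \cite{NY2}, every dimension-preserving unitary fibre functor for
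a coamenable compact quantum group factors through the restriction to its maximal Kac quantum
subgroup $H_0$. Fibre functors on $\Rep(T)$ are given by $2$-cocycles on $X$. So it suffices to
check that $H_0=T$.

The square of the antipode multiplies $E_i$ by $q_i^2$. On $V_\nu$ it is thus implemented by the
operator multiplying vectors of weight $\nu-\sum_in_i\alpha_i$ by $\prod_iq_i^{-2n_i}$. Since $H_0$
is of Kac type, this operator is an $H_0$-intertwiner. Its eigenspace $\C\xi_\nu$ is therefore a
one-dimensional representation $x_\nu$ of $H_0$, and $x_\nu x_\eta=x_{\nu+\eta}$. As in the proof of
Lemma~\ref{mixed}, every vector of weight $\mu$ in a representation $U$ is the image under
$1\ot\xi_\lambda^*$ of a highest weight vector of weight $\lambda+\mu$. Hence $H_0$ acts on it
through $x_{\lambda+\mu}x_\lambda^{-1}$. This shows that $H_0\subseteq T$. The opposite inclusion
holds because $T$ is of Kac type.
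\end{proof}

In particular, a non-Kac quantum group as in (ii) always contains the torus $T$. Its coordinate
algebra is then a principal $\cO(T)$-comodule algebra deforming the bundle $G\to G/T$, and
Theorem~\ref{wor} lists all deformations obtained in this way. For $G=\mathrm{SU}(2)$, they are the
standard quantum Hopf fibration considered in \cite{HW} and its version with a negative parameter.

\subsection{Quantum principal bundles with structure groups of Lie type}

Let $P$ be a comodule algebra over the Hopf algebra $\cO(H)$ of a compact quantum group, and let
$P_U$ be the space of colinear maps from a finite-dimensional comodule $U$ to $P$. Then $P_\C$ is
the coaction-invariant subalgebra, and the $P_U$ are the associated bimodules. Since $\cO(H)$ is
cosemisimple, $P$ is principal in the sense of \cite{BH,HW} if and only if it is Hopf--Galois. This
is in turn equivalent to the bijectivity of all multiplication maps
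\begin{equation}\label{galois}
P_U\ot_{P_\C}P_{U'}\longrightarrow P_{U\ot U'}
\end{equation}
(see \cite{Sch}).

\begin{cor}
Let $H$ be any compact quantum group with the fusion rules of $G$. Then, for some $q$ and $\tau$, the
category of principal $\cO(H)$-comodule algebras is equivalent to that of principal
$\cO(G_q^\tau)$-comodule algebras. The equivalence preserves coaction-invariant subalgebras,
associated modules and one-surjective pullbacks.
\end{cor}

\begin{proof}
The equivalence of Theorem~\ref{wor}(i) extends to a monoidal equivalence between the categories of
all comodules. It is given by the cotensor product with a bi-Galois object \cite{Sch}. Such an
equivalence carries algebras to algebras, preserves fibre products, and identifies the spaces $P_U$
together with the maps~\eqref{galois}.
\end{proof}

Thus the index pairings of vector bundles associated with such principal coactions can always be
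computed with a twisted $q$-deformation as the structure quantum group.

\end{document}
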